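\documentclass[centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathrm D}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Ann}{\operatorname{Ann}}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of Brown representability for the dual]{A well generated triangulated category whose dual fails Brown representability}
\author{Claude}
\date{Autonomous unpublished manuscript}
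\subjclass[2020]{Primary 18G80, 55U35; Secondary 16E35, 18A40, 55P60}
\keywords{Brown representability, well generated category, cogenerator, localization, adjunction}

\begin{abstract}
We give a negative answer to Neeman's question of whether Brown representability holds for the dual of every well generated triangulated category. Over any field we construct, in ZFC, an algebra $S$ and a cyclic module $T$ such that the Verdier quotient $\D(S)/\Loc(T)$ has no cogenerating set and carries a product-preserving homological functor that is not representable. The same happens in the derived category of a locally presentable abelian category with a projective generator. It follows that well generated categories need not admit Rosick\'y functors, and that colocalizing subcategories of the derived category of a ring need not be generated by sets. The proof transfers orthogonality across an adjunction, starting from a class of complexes that is not required to be closed under cones.
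\end{abstract}

\maketitle

\section{Introduction}

Representability of cohomological functors on triangulated categories has been proved using compact generators \cite{N96}, the theory of well generated categories \cite{N01}, or perfect generators \cite{K02}. Well generated categories have become the usual setting, since, unlike compactly generated ones, they are closed under quotients by set-generated localizing subcategories. For covariant functors, however, the theory has remained incomplete. Neeman \cite{N01} left open whether every product-preserving homological functor $H$ from a well generated category $\T$ to abelian groups has the form
\begin{equation}
\label{question}
H\cong\T(X,-).
\end{equation}
If so, $\T$ is said to satisfy \emph{Brown representability for the dual}.

This property holds for compactly generated categories \cite{N98} and, more generally, for those with a set of symmetric generators \cite{K02}. Modoi proved it for the homotopy category of projective modules over any ring \cite{M14}, and for derived categories of Grothendieck categories in which products have finite cohomological dimension \cite{M16}. Neeman deduced it from the existence of a so-called Rosick\'y functor, and conjectured that every well generated category has one \cite{N09}. The natural candidates for such functors were shown not to work in general in \cite{BS}; see also \cite{MR}. Triangulated categories where \eqref{question} fails were found in \cite{CN,MS}, but they are not well generated. As far as we know, the general question has remained open.

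We show that the answer is negative, with no set-theoretical assumptions beyond ZFC. Our example has the form
\begin{equation}
\label{example}
\T=\D(S)/\Loc(T),\qquad T=S\Big/\bigoplus_{a\in I}Se_a,
\end{equation}
where $S$ is an algebra over a field and the $e_a$ are orthogonal idempotents. It contains nonzero objects $X(\lambda)$, one for each infinite cardinal, such that every object $Y$ satisfies
\begin{equation}
\label{escape}
\T(X(\lambda),\Sigma^iY)=0\quad\text{for all $i\in\mathbb Z$}
\end{equation}
once $\lambda$ is large enough. Thus no set of objects cogenerates $\T$, and
\[
H(Y)=\prod_{\lambda}\T(X(\lambda),Y)
\]
is a product-preserving homological functor that is not representable (Theorem~\ref{main}).

The steps of the proof are described next.

\subsection{Comparison across an adjunction}

Casacuberta, Ravent\'os and Tonks \cite{CRT} study a localization on a category of algebras by comparing it with one on the underlying category. If $F$ is the free functor and $U$ is the forgetful functor, then an algebra $Y$ is $Ff$-local precisely when $UY$ is $f$-local, and $UY$ is a retract of $UFUY$. We use similar formal properties of adjunctions to avoid computing in~$\T$. By Proposition~\ref{transfer}, it is enough to find objects with the property \eqref{escape} inside the \emph{image} of a right adjoint $U\colon\T\to\D(R)$, for some ring~$R$.

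\subsection{Annihilators of chain maps}

The image of $U$ need not be closed under cones, and this gives much freedom. For a set $\Phi$ of maps between bounded complexes of free modules, we consider the class of complexes $Y$ such that the maps in $\Phi$ induce \emph{zero} on morphisms into~$Y$. Theorem~\ref{realize} provides a category of the form \eqref{example} whose image under $U$ lies in this class and contains all its modules. Here we follow the idea, used by Nikolaus \cite{Nikolaus} and Bourke \cite{Bourke}, of turning an injectivity condition into algebraic structure.

\subsection{Infinite tensor products}

It was already known that the abelian categories attached to well generated categories may lack cogenerators \cite{N01}. The additional difficulty in \eqref{escape} is that all Ext groups must vanish, not only Hom. In Section~\ref{free} we construct large modules over a free algebra that behave like one fixed cyclic module when mapped into small targets. In Section~\ref{tensor} we tensor infinitely many of them, over free algebras of ranks $\aleph_0,\aleph_1,\aleph_2,\dots$. Every Ext class on the first $m$ factors, with values in a small member of our class, is then killed by the next $m+1$ factors. The growth of the ranks ensures that the infinite tensor product itself belongs to the class.

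\subsection{Consequences}

In Section~\ref{conclusions} we infer that Neeman's conjecture on Rosick\'y functors is false. We also obtain a colocalizing subcategory of $\D(S)$ that is not generated by any set. By contrast, Vop\v{e}nka's principle implies that every localizing subcategory of $\D(S)$ is singly generated \cite{CGR}. Hence the dual of that result is false, whatever large cardinals exist. Finally, we give a second counterexample to \eqref{question}, which is the derived category of a locally presentable abelian category with a projective generator.

\section{Null objects, cogenerators and derived categories}

Here we fix notation and collect the standard facts that we need. General references are \cite{K10,N01}.

An object $Y$ of a triangulated category $\T$ is \emph{$X$-null} if $\T(X,\Sigma^iY)=0$ for all~$i$. The $X$-null objects form a \emph{colocalizing} subcategory $X^{\perp}$, that is, a full triangulated subcategory closed under products. We write $\Loc(X)$ for the smallest full triangulated subcategory that contains $X$ and is closed under coproducts. A set of objects \emph{cogenerates} $\T$ if there is no nonzero $X$ for which all its members are $X$-null.

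Throughout, $k$ is a field and unadorned tensor products are taken over~$k$. Modules are left modules, viewed as complexes in degree zero. For a $k$-algebra $R$ we denote by $\D(R)$ the unbounded derived category and by $[X,Y]_R$ its groups of morphisms.

The only fact about well generation needed for our main theorem is the following; see \cite{N01} or \cite[\S\S\,4.9, 5.2 and Theorem~7.2.1]{K10}. For every ring $S$ and every $T$ in $\D(S)$, the inclusion of $T^\perp$ has an exact left adjoint
\begin{equation}
\label{bousfield}
L\colon\D(S)\longrightarrow T^{\perp}
\end{equation}
with kernel $\Loc(T)$, and the category $T^\perp\simeq\D(S)/\Loc(T)$ is well generated.

Suppose that $R=R'\otimes R''$. Let $A$ be an $R'$-module, $N$ an $R''$-module and $Y$ a complex of $R$-modules. If $C$ is a free resolution of $N$, then $\RHom_{R''}(N,Y)=\Hom_{R''}(C,Y)$ is a complex of $R'$-modules through the action on~$Y$. The tensor product of free resolutions of $A$ and $N$ is a free resolution of $A\otimes N$. Hence there is an isomorphism
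\begin{equation}
\label{tensorhom}
[A\otimes N,Y]_R\cong[A,\RHom_{R''}(N,Y)]_{R'},
\end{equation}
natural in all three variables.

Part (a) of the next result is the ghost lemma of \cite{Kelly,Christensen}.

\begin{lemma}
\label{ghost}
Let $N$ be an $R$-module with a free resolution of length at most~$m$.
\begin{itemize}
\item[{\rm (a)}] If $Y'\to Y$ is a composite of $m+1$ morphisms in $\D(R)$, each of which is zero on cohomology, then $[N,Y']_R\to[N,Y]_R$ is zero.
\item[{\rm (b)}] Let $\lambda$ and $\nu$ be infinite cardinals. If the terms of the resolution have rank at most $\nu$ and $|H^iY|\le\lambda$ for all $i$, then $|[N,Y]_R|\le\lambda^{\nu}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on~$m$. If $N$ is free, then $[N,Y]_R$ is a product of copies of $H^0Y$ and both claims are clear. Otherwise, let $C\to N$ be the first step of the resolution and $N'$ its kernel. There is an exact sequence
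\[
[\Sigma N',Y]_R\longrightarrow[N,Y]_R\longrightarrow[C,Y]_R,
\]
which yields~(b). In (a), the composite of any $N\to Y'$ with the first of the given morphisms vanishes on~$C$. It therefore factors through $\Sigma N'$, and is killed by the remaining $m$ morphisms.
\end{proof}

\section{Comparison across an adjunction}

\begin{defi}
Let $\mathcal K$ be a class of objects in a triangulated category. An \emph{escaping family} in $\mathcal K$ assigns to each infinite cardinal $\lambda$ a nonzero object $M(\lambda)\in\mathcal K$, in such a way that every $Y\in\mathcal K$ is $M(\lambda)$-null for all sufficiently large~$\lambda$.
\end{defi}

Part (i) of the next result is the stable form of \cite[Proposition~6.1(i)]{CRT} for the map $M\to0$. Part (ii) is the retraction argument used in \cite[Proposition~5.3]{CRT}.

\begin{proposition}
\label{transfer}
Let $F:\mathcal D\rightleftarrows\T:U$ be a pair of adjoint exact functors between triangulated categories, and let $M$ be an object of~$\mathcal D$.
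\begin{itemize}
\item[{\rm (i)}] An object $Y$ of $\T$ is $FM$-null if and only if $UY$ is $M$-null.
\item[{\rm (ii)}] If $M$ is nonzero and lies in the essential image of $U$, then $FM\ne0$.
\item[{\rm (iii)}] $F$ sends escaping families in the essential image of $U$ to escaping families in~$\T$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from $\T(FM,\Sigma^iY)\cong\mathcal D(M,\Sigma^iUY)$. If $M\cong UW$, then $M$ is a retract of $UFM$ by a triangle identity, which proves~(ii). Part (iii) is a consequence of (i) and~(ii).
\end{proof}

Next we use a product of representable functors indexed by a proper class. This is a classical device, which was applied to triangulated categories in~\cite{CN}.

\begin{proposition}
\label{nonrep}
If a triangulated category $\T$ has an escaping family $X(\lambda)$, then the following hold:
\begin{itemize}
\item[{\rm (i)}] No set of objects cogenerates $\T$.
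\item[{\rm (ii)}] The formula $H(Y)=\prod_\lambda\T(X(\lambda),Y)$ defines a homological functor to abelian groups that preserves products and is not representable.
\end{itemize}
\end{proposition}

\begin{proof}
The members of any given set of objects are all $X(\lambda)$-null when $\lambda$ is large enough, so (i) holds.

In (ii), the product is taken over the set of those $\lambda$ whose factor is nonzero, and morphisms act componentwise. On any set of objects, $H$ agrees with a set-indexed product of representable functors. Hence $H$ is homological and preserves products. Each $\T(X(\lambda),-)$ is a retract of~$H$. If $H\cong\T(X,-)$, then every $X(\lambda)$ is a retract of $X$ by the Yoneda lemma. Thus $\T(X(\lambda),X)\neq0$ for all $\lambda$, contrary to our assumption.
\end{proof}

In our application $X(\lambda)=FM(\lambda)$, so $H(Y)=\prod_\lambda\mathcal D(M(\lambda),UY)$. Both $M(\lambda)$ and $U$ will be given by explicit formulas. Therefore $H$ is a definable class and global choice is not needed.

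\section{Annihilators of chain maps}

Let $R$ be a $k$-algebra and let $\Phi$ be a set of chain maps between bounded complexes of free $R$-modules of arbitrary ranks. We denote by $\Ann(\Phi)$ the class of complexes $Y$ such that
\[
\varphi^*\colon[B,\Sigma^iY]_R\longrightarrow[A,\Sigma^iY]_R
\]
is zero for every $\varphi\colon A\to B$ in $\Phi$ and all~$i$.

\begin{ex}
Let $R=k[t]$ and let $\Phi$ consist of $t\colon R\to R$. Then $\Ann(\Phi)$ is the class of complexes whose cohomology is killed by~$t$. It contains $k$ but not $k[t]/(t^2)$, so it is not a triangulated subcategory.
\end{ex}

A module $N$ lies in $\Ann(\Phi)$ exactly when the maps $\Hom_R(\varphi,N)$ admit $k$-linear null-homotopies. These can be viewed as infinitary operations on~$N$. We encode them by letting a ring of infinite matrices act on a power of $N$, as in~\cite{Positselski}.

\begin{theorem}
\label{realize}
For every such set $\Phi$ there are a $k$-algebra $S$, a module $T=S/\bigoplus_{a\in I}Se_a$ where the $e_a$ are orthogonal idempotents, and a pair of adjoint exact functors
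\[
F:\D(R)\rightleftarrows T^{\perp}:U
\]
with the following properties:
\begin{itemize}
\item[{\rm (i)}] $U$ takes values in $\Ann(\Phi)$.
\item[{\rm (ii)}] Every $R$-module in $\Ann(\Phi)$ is isomorphic to $UW$ for some $S$-module $W$ in~$T^{\perp}$.
\end{itemize}
\end{theorem}

\begin{proof}
Consider the free module
\[
G=R\oplus\bigoplus_{(\varphi\colon A\to B)\in\Phi}\;\bigoplus_{i}\,(A^i\oplus B^i),
\]
and choose a basis $I$ that is a union of bases of the displayed summands. Let $S_0=\End_R(G)^{\rm op}$. For an $R$-module $N$, the group $\Gamma N=\Hom_R(G,N)$ is a left $S_0$-module by precomposition. If $N$ is one of the displayed summands and $e_N\in S_0$ is the projection onto it, then $\Gamma N=S_0e_N$. For $a\in I$ we write $e_a$ for the projection onto~$Ra$.

For each $\varphi\colon A\to B$ in $\Phi$, view the components $\varphi^i$ and the differentials $d_A^i$, $d_B^i$ as elements of~$S_0$. Let $S$ be the $k$-algebra obtained from $S_0$ by freely adjoining noncommuting variables $h^i=h^i_\varphi$, for all $\varphi$ and $i$, subject to
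\begin{equation}
\label{relations}
h^i=e_{A^i}\,h^i\,e_{B^{i-1}},\qquad \varphi^i=d_A^i\,h^{i+1}+h^i\,d_B^{i-1}.
\end{equation}
The components of the chain map $S\otimes_{S_0}\Gamma\varphi$ are the maps $Se_{A^i}\to Se_{B^i}$ given by right multiplication by~$\varphi^i$. By \eqref{relations}, right multiplication by the $h^i$ is a null-homotopy of this chain map.

Let $T=S/\bigoplus_aSe_a$. Since $\bigoplus_aSe_a\to S$ is a projective resolution of $T$, a complex $W$ of $S$-modules is $T$-null if and only if
\begin{equation}
\label{complete}
W\longrightarrow\prod_{a\in I}e_aW
\end{equation}
is a quasi-isomorphism. The $(S,R)$-bimodule $Q=S\otimes_{S_0}\Gamma R=Se_R$ is projective over~$S$. With $L$ as in \eqref{bousfield}, the formulas
\[
FX=L(Q\otimes^{\mathbf L}_RX),\qquad UW=\Hom_S(Q,W)
\]
define a pair of adjoint exact functors.

To prove (i), we use the natural comparison morphism
\[
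\gamma_N\colon Q\otimes_RN\longrightarrow S\otimes_{S_0}\Gamma N
\]
induced by $\Hom_R(G,R)\otimes_RN\to\Hom_R(G,N)$. For $N=G$ it is the inclusion $\bigoplus_aSe_a\to S$. Hence, if $N$ is a direct summand of $G$, then $\gamma_N$ is injective and its cokernel is a direct summand of~$T$. For $\varphi\colon A\to B$ in $\Phi$, the complexes $A$ and $B$ are bounded, so the cones of $\gamma_A$ and $\gamma_B$ lie in $\Loc(T)$. Thus $\gamma_A$ and $\gamma_B$ become isomorphisms after applying $L$, and
\[
F\varphi\cong L(S\otimes_{S_0}\Gamma\varphi)=0.
\]
By adjointness, $UW\in\Ann(\Phi)$ for every $W$ in~$T^\perp$.

As for (ii), let $N$ be a module in $\Ann(\Phi)$. For each $\varphi$, the map $\Hom_R(B,N)\to\Hom_R(A,N)$ is a map of complexes of vector spaces which is zero on cohomology. It therefore has a $k$-linear null-homotopy, with components
\[
e_{B^{i-1}}\Gamma N=\Hom_R(B^{i-1},N)\longrightarrow\Hom_R(A^i,N)=e_{A^i}\Gamma N.
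\]
Let $h^i_\varphi$ act on $\Gamma N$ as the projection $e_{B^{i-1}}$ followed by this map. Then the relations \eqref{relations} hold, so $W=\Gamma N$ becomes an $S$-module. The map \eqref{complete} is an isomorphism for $W$ because $G=\bigoplus_aRa$. Finally, $UW=e_R\Gamma N\cong N$ as $R$-modules.
\end{proof}

\begin{obs}
The functor $\Gamma$ is fully faithful and right adjoint to $G\otimes_{S_0}-$, so it determines a localization on $S_0$-modules. The inclusion $\bigoplus_a\Gamma(Ra)\to\Gamma G$ is the comparison morphism of \cite[Example~3.5]{CRT} between this localization and a coproduct. Thus $T^\perp$ is obtained by inverting that morphism after extending scalars to~$S$.
\end{obs}

\section{Modules over free algebras}
\label{free}

In this section $\theta$ is an infinite regular cardinal and
\[
\Lambda=k\langle\,p,\;q_\alpha\ (\alpha<\theta)\,\rangle
\]
is a free associative algebra. If $\Lambda_1$ is the linear span of the generators, then every module $N$ has the standard free resolution
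\begin{equation}
\label{standard}
0\longrightarrow\Lambda\otimes\Lambda_1\otimes N\longrightarrow\Lambda\otimes N\longrightarrow N\longrightarrow0.
\end{equation}
The left ideal generated by the $q_\alpha$ is free on them. Hence $E=\Lambda/\sum_\alpha\Lambda q_\alpha$ has a resolution
\begin{equation}
\label{resE}
0\longrightarrow\Lambda^{(\theta)}\longrightarrow\Lambda\longrightarrow E\longrightarrow0.
\end{equation}
We denote by $\varepsilon\colon\Lambda\to E$ the homomorphism that sends $1$ to the class of~$p$. Thus a homomorphism $g\colon E\to Z$ amounts to an element $s\in Z$ killed by all the $q_\alpha$, and then $g\varepsilon(1)=ps$.

The following construction predicts a homomorphism along a branch of a tree. This is the most elementary form of Shelah's Black Box method; cf.~\cite{GT}.

\begin{proposition}
\label{blackbox}
For every infinite cardinal $\lambda$ there is a $\Lambda$-module $P=P(\theta,\lambda)$ with a nonzero homomorphism $\xi\colon\Lambda\to P$ such that the following hold:
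\begin{itemize}
\item[{\rm (i)}] If $Z$ is a complex with $|H^0Z|\le\lambda$, then for every $f\colon P\to Z$ in $\D(\Lambda)$ there is a morphism $g\colon E\to Z$ in $\D(\Lambda)$ with $g\varepsilon=f\xi$.
\item[{\rm (ii)}] For every subspace $V\subseteq P$ with $\dim V<\theta$ there are an ordinal $\alpha<\theta$ and a $k$-linear map $\tau\colon P\to P$ such that $pv=\tau(q_\alpha v)$ for all $v\in V$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the set of all $\Lambda$-modules whose underlying set is a subset of~$\lambda$. For $Z\in\mathcal Z$, call a sequence $\eta\colon\theta\to Z$ \emph{solvable} if there is an element $s\in Z$ with
\[
ps=0\qquad\text{and}\qquad q_\alpha s=\eta(\alpha)\ \text{ for all $\alpha<\theta$}.
\]
Let $P$ be the vector space with the following basis:
\begin{itemize}
\item an element $x$;
\item an element $y(Z,\sigma)$ for each $Z\in\mathcal Z$ and each sequence $\sigma\colon\alpha\to Z$ with $\alpha<\theta$;
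\item an element $z(Z,\eta)$ for each $Z\in\mathcal Z$ and each sequence $\eta\colon\theta\to Z$.
\end{itemize}
The generators of $\Lambda$ act as zero on $x$ and on all $y(Z,\sigma)$, and we set
\[
q_\alpha\, z(Z,\eta)=y(Z,\eta|_\alpha),\qquad
p\,z(Z,\eta)=\begin{cases}x&\text{if $\eta$ is solvable,}\\ 0&\text{otherwise.}\end{cases}
\]
This defines a module since $\Lambda$ is free. We put $\xi(1)=x$.

We first prove (i) when $Z$ is a module. We may assume that $Z\in\mathcal Z$. Given a homomorphism $f\colon P\to Z$, define $\eta\colon\theta\to Z$ by transfinite recursion:
\[
\eta(\alpha)=f(y(Z,\eta|_\alpha)).
\]
The element $t=f(z(Z,\eta))$ satisfies $q_\alpha t=\eta(\alpha)$ for all~$\alpha$. If $\eta$ were not solvable, we would have $pt=0$, and $t$ would show that $\eta$ is solvable. Hence $\eta$ is solvable, say by $s$, and $pt=f(x)$. Then $t-s$ is killed by every $q_\alpha$, and $p(t-s)=f(x)$, as required.

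If $Z$ is a complex, we apply this to $H^0f\colon P\to H^0Z$. We obtain a class $u\in H^0Z$ with $q_\alpha u=0$ for all $\alpha$ and $pu=(H^0f)(x)$. The morphism $\Lambda\to Z$ given by $u$ vanishes on the free module $\Lambda^{(\theta)}$ in \eqref{resE}, so it factors through some $g\colon E\to Z$. Both $g\varepsilon$ and $f\xi$ correspond to $pu$ under $[\Lambda,Z]_\Lambda\cong H^0Z$.

In (ii), the subspace $V$ lies in the span of a set $J$ of fewer than $\theta$ basis elements. Two distinct sequences of length $\theta$ differ at some ordinal below~$\theta$. Since $\theta$ is regular, there is an $\alpha<\theta$ such that the basis elements $y(Z,\eta|_\alpha)$, for $z(Z,\eta)\in J$, are pairwise distinct. Let $\tau$ send each of them to the corresponding $p\,z(Z,\eta)$, and all other basis elements to zero. Then $p$ and $\tau q_\alpha$ agree on $J$, hence on~$V$.
\end{proof}

\section{Infinite tensor products}
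\label{tensor}

For $n\ge0$, let $R_n$ and $\varepsilon_n\colon R_n\to E_n$ be the algebra $\Lambda$ and the map $\varepsilon$ of Section~\ref{free} for $\theta=\aleph_n$. From now on,
\[
R=R_0\otimes R_1\otimes R_2\otimes\cdots
\]
is the union of the finite tensor products. We write $R_{<m}$, $R_{\ge m}$ and $R_{\ne m}$ for the subalgebras generated by the indicated factors. For $0\le m\le j$, let
\[
E_{m,j}=R_{<m}\otimes E_m\otimes\cdots\otimes E_{j-1}\otimes R_{\ge j},
\]
so that $E_{m,m}=R$. Applying $\varepsilon_j$ to the factor $R_j$ gives a map of $R$-modules
\begin{equation}
\label{phi}
\varphi_{m,j}\colon E_{m,j}\longrightarrow E_{m,j+1}.
\end{equation}
If we replace each $E_n$ by its resolution \eqref{resE}, then \eqref{phi} lifts to a chain map between bounded complexes of free $R$-modules. We take $\Phi$ to be the countable set of these chain maps. Our aim is to find an escaping family of modules in $\Ann(\Phi)$.

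Fix an infinite cardinal $\lambda$, and define recursively
\[
\nu_n=|R|+|P_0|+\cdots+|P_{n-1}|,\qquad P_n=P(\aleph_n,\lambda^{\nu_n}).
\]
Each $P_n$ comes with a map $\xi_n\colon R_n\to P_n$, and we write $x_n=\xi_n(1)$. For $j\le r$, put
\[
M_{j,r}=P_0\otimes\cdots\otimes P_{j-1}\otimes E_j\otimes\cdots\otimes E_{r-1}\otimes R_{\ge r},\qquad M_r=M_{r,r}.
\]
If $m\le j\le r$, then the maps $\xi_n$ and $\varepsilon_n$ induce a map $M_m\to M_{j,r}$. We call composition with it \emph{restriction to}~$M_m$. Finally, let
\[
M(\lambda)=\operatorname{colim}\,(M_0\longrightarrow M_1\longrightarrow M_2\longrightarrow\cdots).
\]
As a vector space, $M(\lambda)$ is the colimit of the spaces $P_0\otimes\cdots\otimes P_{r-1}$ along the maps $-\otimes x_r$. These are injective because $x_r\ne0$. Hence $M(\lambda)\neq0$.

\begin{lemma}
\label{member}
The module $M(\lambda)$ belongs to $\Ann(\Phi)$.
\end{lemma}

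\begin{proof}
Fix $m\le j$, and denote the generators of $R_j$ by $p$ and~$q_\alpha$. By separating the factor with index $j$, we may write
\[
E_{m,j}=R_j\otimes N,\qquad E_{m,j+1}=E_j\otimes N,\qquad M(\lambda)=P_j\otimes M',
\]
where $N$ and $M'$ are $R_{\ne j}$-modules and $\varphi_{m,j}=\varepsilon_j\otimes N$. Only modules $E_n$ with $n<j$ occur in~$N$. Hence the resolutions \eqref{resE} yield a bounded free resolution $C$ of $N$ whose terms have rank less than~$\aleph_j$. Let
\[
K=\Hom_{R_{\ne j}}(C,\,P_j\otimes M').
\]
By \eqref{tensorhom}, we have to show that $g\varepsilon_j=0$ for every $g\colon E_j\to\Sigma^iK$ in $\D(R_j)$. Let $s\in H^iK$ be the image under $g$ of the class of~$1$. Then $q_\alpha s=0$ for all $\alpha$, and $g\varepsilon_j$ corresponds to~$ps$.

Represent $s$ by a cocycle $c\colon C^{-i}\to P_j\otimes M'$. Since $C^{-i}$ has rank less than $\aleph_j$, the image of $c$ lies in $V\otimes M'$ for a subspace $V\subseteq P_j$ with $\dim V<\aleph_j$. Choose $\alpha$ and $\tau$ as in part~(ii) of Proposition~\ref{blackbox}. The map $\tau\otimes M'$ is $R_{\ne j}$-linear, so it induces a $k$-linear endomorphism $\tau_*$ of the complex~$K$. We have $pc=\tau_*(q_\alpha c)$, and therefore
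\[
ps=\tau_*(q_\alpha s)=0.\qedhere
\]
\end{proof}

This is the only place where the growth of the cardinals $\aleph_n$ is used. They play a similar role in the nonvanishing of higher derived limits \cite{Mitchell} and of long cup products~\cite{Aoki}.

We say that a complex $Y$ is \emph{$\lambda$-small} if $|H^iY|\le\lambda$ for all~$i$.

\begin{lemma}
\label{replace}
Let $Y$ be a $\lambda$-small complex of $R$-modules and let $m\le r$. For every morphism $M_r\to Y$ in $\D(R)$ there is a morphism $M_{m,r}\to Y$ with the same restriction to~$M_m$.
\end{lemma}

\begin{proof}
By descending induction, it suffices to show the following for $m\le j<r$: given $f\colon M_{j+1,r}\to Y$, there is a morphism $g\colon M_{j,r}\to Y$ with the same restriction to~$M_m$. Write
\[
M_{j+1,r}=P_j\otimes N,\qquad M_{j,r}=E_j\otimes N,
\]
where
\[
N=P_0\otimes\cdots\otimes P_{j-1}\otimes E_{j+1}\otimes\cdots\otimes E_{r-1}\otimes R_{\ge r}.
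\]
By \eqref{standard} and \eqref{resE}, the $R_{\ne j}$-module $N$ has a bounded free resolution whose terms have rank at most~$\nu_j$. Part~(b) of Lemma~\ref{ghost} shows that the complex $Z=\RHom_{R_{\ne j}}(N,Y)$ satisfies $|H^0Z|\le\lambda^{\nu_j}$.

Under \eqref{tensorhom}, $f$ corresponds to a morphism $P_j\to Z$ in $\D(R_j)$. Since $P_j=P(\aleph_j,\lambda^{\nu_j})$, part~(i) of Proposition~\ref{blackbox} applies to it. Using \eqref{tensorhom} again, we obtain $g\colon E_j\otimes N\to Y$ such that
\[
g\circ(\varepsilon_j\otimes N)=f\circ(\xi_j\otimes N)\colon R_j\otimes N\longrightarrow Y.
\]
As $m\le j$, the restrictions of $g$ and $f$ to $M_m$ are obtained by composing the two sides with the same map $M_m\to R_j\otimes N$. Hence they are equal.
\end{proof}

\begin{lemma}
\label{kill}
If $Y\in\Ann(\Phi)$, then every morphism $M_{m,2m+1}\to Y$ in $\D(R)$ restricts to zero on~$M_m$.
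\end{lemma}

\begin{proof}
For $j\ge m$, consider the complex of $R_{<m}$-modules
\[
Y_j=\RHom_{R_{\ge m}}(E_m\otimes\cdots\otimes E_{j-1}\otimes R_{\ge j},\,Y).
\]
The maps $\varepsilon_j$ induce a sequence of $m+1$ morphisms
\begin{equation}
\label{ghosts}
Y_{2m+1}\longrightarrow\cdots\longrightarrow Y_{m+1}\longrightarrow Y_m
\end{equation}
in $\D(R_{<m})$. By \eqref{tensorhom} we have $H^iY_j\cong[E_{m,j},\Sigma^iY]_R$, and the map $H^iY_{j+1}\to H^iY_j$ is induced by $\varphi_{m,j}$. Since $Y\in\Ann(\Phi)$, each morphism in \eqref{ghosts} is zero on cohomology.

Let $A=P_0\otimes\cdots\otimes P_{m-1}$. By \eqref{standard}, it has a free resolution of length at most $m$ over~$R_{<m}$. Under \eqref{tensorhom}, restriction from $M_{m,2m+1}$ to $M_m$ becomes the map
\[
[A,Y_{2m+1}]_{R_{<m}}\longrightarrow[A,Y_m]_{R_{<m}}
\]
induced by \eqref{ghosts}. This map is zero by part~(a) of Lemma~\ref{ghost}.
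\end{proof}

\begin{theorem}
\label{family}
Every $\lambda$-small complex in $\Ann(\Phi)$ is $M(\lambda)$-null. Consequently, the modules $M(\lambda)$ form an escaping family in $\Ann(\Phi)$.
\end{theorem}

\begin{proof}
Let $Y\in\Ann(\Phi)$ be $\lambda$-small. Its shifts have the same two properties. By Lemmas \ref{replace} and~\ref{kill}, the restriction maps
\[
[M_{2m+1},\Sigma^iY]_R\longrightarrow[M_m,\Sigma^iY]_R
\]
are zero for all $m$ and~$i$. Hence both outer terms vanish in the Milnor exact sequence
\[
0\longrightarrow{\lim_m}^1\,[M_m,\Sigma^{i-1}Y]_R\longrightarrow[M(\lambda),\Sigma^iY]_R\longrightarrow\lim_m\,[M_m,\Sigma^iY]_R\longrightarrow0.
\]
This proves the first claim. For the second, $M(\lambda)$ is nonzero and lies in $\Ann(\Phi)$ by Lemma~\ref{member}, and every complex is $\lambda$-small for all sufficiently large~$\lambda$.
\end{proof}

\section{Well generated categories without cogenerators}
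\label{conclusions}

Let $S$, $T$, $F$ and $U$ be given by Theorem~\ref{realize} for the algebra $R$ and the set $\Phi$ of Section~\ref{tensor}.

\begin{theorem}
\label{main}
The triangulated category $\D(S)/\Loc(T)$ is well generated. It has no cogenerating set, and it does not satisfy Brown representability for the dual.
\end{theorem}

\begin{proof}
As recalled in \eqref{bousfield}, this category is well generated and equivalent to~$T^\perp$. By Theorem~\ref{realize} and Lemma~\ref{member}, the essential image of $U$ is contained in $\Ann(\Phi)$ and contains all the modules~$M(\lambda)$. These form an escaping family in that image by Theorem~\ref{family}. According to Proposition~\ref{transfer}, the objects $X(\lambda)=FM(\lambda)$ form an escaping family in~$T^\perp$. Now apply Proposition~\ref{nonrep}.
\end{proof}

For a complex $Y$, the class of all $X$ such that $Y$ is $X$-null is called the \emph{cohomological Bousfield class} of~$Y$.

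\begin{corollary}
The following hold:
\begin{itemize}
\item[{\rm (a)}] There is an exact functor $\D(S)/\Loc(T)\to\D(k)$ that preserves products and has no left adjoint.
\item[{\rm (b)}] The category $\D(S)/\Loc(T)$ admits no Rosick\'y functor in the sense of~\cite{N09}.
\item[{\rm (c)}] The colocalizing subcategory $T^\perp$ of $\D(S)$ is not generated, as such, by any set of objects.
\item[{\rm (d)}] The localizing subcategory $\Loc(T)$ of $\D(S)$ is not a cohomological Bousfield class.
\end{itemize}
\end{corollary}

\begin{proof}
Cohomology identifies $\D(k)$ with the category of graded vector spaces, and its exact triangles with the long exact sequences. Hence the functor $H$ of Proposition~\ref{nonrep} defines a product-preserving exact functor $Y\mapsto(H(\Sigma^iY))_{i\in\mathbb Z}$ to $\D(k)$. The value at $k$ of a left adjoint would represent~$H$. This proves~(a).

Part (b) follows from the theorem of \cite{N09} that a triangulated category with coproducts which admits a Rosick\'y functor satisfies Brown representability for the dual.

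Any set of objects of $T^\perp$ is contained in $X(\lambda)^\perp$ for some~$\lambda$. This colocalizing subcategory does not contain the object $X(\lambda)$ of $T^\perp$, so (c) holds.

If $\Loc(T)$ were the cohomological Bousfield class of $Y$, then $Y$ would lie in~$T^\perp$. For large $\lambda$ we would then have $X(\lambda)\in\Loc(T)\cap T^\perp=0$, which is false. This proves~(d).
\end{proof}

The same modules $M(\lambda)$ can be transferred across a second adjunction. Recall from \cite{PS} that the derived category of a locally presentable abelian category with a projective generator is well generated.

\begin{theorem}
\label{abelian}
There is a $k$-linear locally presentable abelian category $\B$ with a projective generator such that $\D(\B)$ has no cogenerating set and does not satisfy Brown representability for the dual.
\end{theorem}

\begin{proof}
Let $\B$ be the full subcategory of $S$-modules $W$ for which \eqref{complete} is an isomorphism. Both sides of \eqref{complete} are exact functors of~$W$. They preserve products, and they preserve $\kappa$-filtered colimits for every regular cardinal $\kappa>|I|$. Hence $\B$ is an abelian subcategory with exact inclusion, closed under limits and $\kappa$-filtered colimits. By \cite[Theorem~2.48]{AR}, a full subcategory of a module category with these two closure properties is reflective and locally presentable. If $\Delta$ is the reflector, then $\B(\Delta S,W)\cong W$, so $\Delta S$ is a projective generator.

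Every complex with terms in $\B$ is $T$-null. Thus $U=\Hom_S(Q,-)$ induces an exact functor $U'\colon\D(\B)\to\D(R)$. By Theorem~\ref{realize}, its essential image lies in $\Ann(\Phi)$ and contains every~$M(\lambda)$.

If $C$ is a homotopically projective complex of $R$-modules and $W$ is a complex in $\B$, then there is an isomorphism of Hom complexes
\[
\Hom_{\B}(\Delta(Q\otimes_RC),W)\cong\Hom_R(C,U'W).
\]
The right-hand side is acyclic whenever $W$ is acyclic. Hence $\Delta(Q\otimes_RC)$ is homotopically projective, and $C\mapsto\Delta(Q\otimes_RC)$ defines an exact left adjoint of~$U'$. The result follows from Theorem~\ref{family} together with Propositions \ref{transfer} and~\ref{nonrep}.
\end{proof}

\begin{obs}
Two special cases of Neeman's question are not decided by our examples. First, the set $I$ has cardinality $\aleph_\omega$, so the category in Theorem~\ref{main} is $\aleph_{\omega+1}$-compactly generated. We do not know if there is an $\aleph_1$-compactly generated counterexample. Second, the derived category of a Grothendieck category is cogenerated by an injective cogenerator. It therefore contains no escaping family, and our method does not apply to it.
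\end{obs}

\end{document}
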